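\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Theorem~\ref{thm:lehmer}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\hh}{\hat{h}}
\newcommand{\hcrit}{h_{\mathrm{crit}}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\labelenumi}{(\Alph{enumi})}
\numberwithin{equation}{section}

\title{Lehmer's Problem and Galois Groups for Rational Maps over Function Fields}
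\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dynamical Lehmer conjecture predicts that a wandering point of degree $D$ has canonical height at least a constant multiple of $1/D$. We prove a lower bound polynomial in $1/D$ for every non-isotrivial rational map over a complex function field. Outside the Latt\`es case our bound is $D^{-r-\epsilon}$, where $r$ is the number of independent infinite critical orbits. For $r=1$, which includes the polynomials $z^d+c$, this is the conjecture up to $\epsilon$. We show that different parts of the dynamics require different branch points, and we then apply the Riemann--Hurwitz formula. We end by showing, with the help of an idea of Doyle, that the Galois groups of periodic points of these maps are doubly exponentially large in the period, and that for $r=1$ they have a bounded number of orbits.
\end{abstract}

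\maketitle

\section{Introduction}\label{sec:intro}

Let $K$ be the function field of a smooth projective complex curve, and let $f\in K(z)$ be a rational map of degree $d\ge2$. A point $x\in\bbP^1(\Kbar)$ is \textbf{preperiodic} if its orbit under $f$ is finite, and \textbf{wandering} otherwise. If $x$ is defined over a finite extension $L/K$, then $x$ is a map from the curve of $L$ to $\bbP^1$, and its height is $h(x):=\deg(x)/[L:K]$. The \textbf{canonical height}
\[
\hh(x):=\lim_{j\to\infty}d^{-j}h(f^j(x))
\]
satisfies $\hh\circ f=d\hh$ and $\hh=h+O(1)$. We call $f$ \textbf{isotrivial} if it is conjugate over $\Kbar$ to a map with constant coefficients. Baker \cite{baker09} showed that if $f$ is not isotrivial, then $\hh$ vanishes exactly at the preperiodic points.

\begin{rem}
By the Lefschetz principle, our results remain true when $\bbC$ is replaced by any algebraically closed field of characteristic zero.
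\end{rem}

A basic problem is to determine how small the canonical height of a wandering point can be. An $n$th preimage of a fixed wandering point has degree $O(d^n)$ and canonical height proportional to $d^{-n}$, and one expects this to be the extreme case. The following is the function field form of the dynamical Lehmer conjecture \cite[Conj. 3.25]{silverman07}.

\begin{conj}\label{conj:lehmer}
If $f$ is not isotrivial, there is a constant $c>0$ such that $\hh(x)\ge c/[K(x):K]$ for every wandering point $x$.
\end{conj}

For general maps, even a bound polynomial in $1/D$, where $D:=[K(x):K]$, has been out of reach. Baker's estimate for averages of Green functions \cite{baker06,baker09} leads to a bound that decays exponentially in $D\log D$, and Baker remarks in \cite{baker06} that it does not seem to give a polynomial one. Over number fields, Habegger and Schmidt \cite{hs21} obtained $D^{-2}$ for certain post-critically finite polynomials (see also \cite{hs26}). Mello \cite{mello} recently obtained $D^{-1-o(1)}$ for monic polynomials congruent to $z^d+c$ modulo $p$, where $d$ is a power of the prime $p$. These arguments rest on congruences modulo a prime number. Over $K$, the bound $D^{-2}$ holds for Latt\`es maps by the corresponding result for elliptic curves \cite{hindry,silverman24}. We know of no earlier polynomial bound for any other non-isotrivial map.

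To state our result, we need one more definition. Two points lie in the same \textbf{grand orbit} if their orbits meet. Let $r$ be the number of grand orbits that contain a wandering critical point of $f$. Then $r\le2d-2$, and $r\le d-1$ if $f$ is a polynomial. By Thurston rigidity, a non-isotrivial map has $r=0$ if and only if it is a Latt\`es map \cite[Thm. 2.2]{mcmullen}. \emph{From now on, we assume that $f$ is neither isotrivial nor Latt\`es}, so that $r\ge1$. Our main result is the following:

\begin{thm}\label{thm:lehmer}
For every $\epsilon>0$ there is a constant $c>0$ such that every wandering point $x\in\bbP^1(\Kbar)$ satisfies
\[
\hh(x)\ge c\,[K(x):K]^{-r-\epsilon}.
\]
\end{thm}

Together with the Latt\`es case, this settles the problem of finding a polynomial bound over $K$. It gives the exponent of Conjecture~\ref{conj:lehmer}, up to $\epsilon$, whenever $r=1$. That case includes $z^d+c$ for nonconstant $c$, and more generally every family with a single free critical orbit. We do not prove the conjecture itself: the $\epsilon$ remains, and for $r\ge2$ we do not reach the exponent $1$.

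The method also applies to the field $K_n$ generated over $K$ by the points of exact period $n$. Since the Galois action commutes with $f$, we have $\log[K_n:K]\le(1+o(1))d^n\log d$. For $z^d+t$ over $\bbC(t)$, the Galois groups are as large as possible by work of Bousch \cite{bousch}, Lau--Schleicher \cite{lau}, and Morton \cite{morton}. Doyle \cite{doyle} extended this to all preperiodic points of $z^2+t$. For general maps, the lower bound for $[K_n:K]$ in the literature is singly exponential in $n$; see \cite{baker09,dinhyap}. We give a short form of our result here and a fuller one in Theorem~\ref{thm:galois_precise}.

\begin{thm}\label{thm:galois}
We have
\[
\liminf_{n\to\infty}\frac{\log[K_n:K]}{d^n\log d}\ge\frac1{r^2}.
\]
If $r=1$, then the number of Galois orbits of points of period $n$ is bounded independently of $n$.
\end{thm}

In \textsection\ref{sec:galois} we extend the argument of \cite{doyle}. There, a parameter of the quadratic family is shown to be a branch point for at most one period, and Riemann--Hurwitz turns this separation into linear disjointness. The proof of Theorem~\ref{thm:lehmer} involves a similar separation among the positions along a single orbit. Each time an iterate of $x$ meets a critical point, the curve of $K(x)$ must pay with a branch point, and different iterates essentially cannot share the cost. We make this precise with an inequality for braids. A long orbit of small points thus forces a large genus, and Riemann--Hurwitz then forces a large degree. The closest earlier result on the genus is due to Ji and Xie \cite{jixie}. They show, without a rate, that the ratio of genus to degree tends to infinity along sequences of distinct dynatomic or preimage curves.

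In \textsection\ref{sec:green} we prove the local estimates that we need, including a sharp form of Baker's inequality. Section~\ref{sec:ramification} bounds the genus from both sides and ends with the proof of Theorem~\ref{thm:lehmer}. We apply the method to periodic points in \textsection\ref{sec:periodic}, and we treat their Galois theory in \textsection\ref{sec:galois}.

\section{Green functions}\label{sec:green}

\subsection{Critical heights}\label{sec:setup}

Let $\hcrit:=\sum_c\hh(c)$, where $c$ runs over the $2d-2$ critical points of $f$ with multiplicity. Since $r\ge1$, we have $\hcrit>0$.

\begin{lem}\label{lem:w}
There are a wandering point $w$ and an integer $k\ge1$ such that
\[
\eta:=\sum_{y\in f^{-k}(w)}(m_y-1)\hh(y)\ge\frac{\hcrit}{r},
\]
where $m_y$ is the local degree of $f^k$ at $y$.
\end{lem}

\begin{proof}
The critical points in some grand orbit contribute at least $\hcrit/r$ to $\hcrit$. Choose $w$ and $k$ so that each such point $c$ satisfies $f^{i_c}(c)=w$ for some $1\le i_c\le k$. If $R$ is the ramification divisor of $f$, then that of $f^k$ is $\sum_{j<k}(f^j)^*R$. It therefore contains the sum of the divisors $(f^{k-i_c})^*(c)$, each taken with the multiplicity of $c$ in $R$. The divisor $(f^{k-i_c})^*(c)$ is supported in $f^{-k}(w)$, and the heights of its points add up to $\hh(c)$.
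\end{proof}

For a finite set $S$ of places of $K$, let $K^S\subset\Kbar$ be the maximal extension unramified outside $S$, and put
\[
D_S(x):=[K^S(x):K^S]\le[K(x):K].
\]
Theorems~\ref{thm:orbit} and~\ref{thm:periodic} below are lower bounds for $D_S(x)$, valid for every $S$. Extending $K$ by a finite extension, conjugating $f$ over it, and enlarging $S$ can only decrease $D_S(x)$, and it multiplies all heights by a fixed integer. In proving these theorems we may therefore assume that:
\begin{itemize}
\item the critical points of $f$ and the points of $f^{-k}(w)$ are $K$-rational, and $w=\infty$;
\item a fixed homogeneous lift $F=(F_1,F_2)$ of $f$ has integral coefficients and unit resultant outside $S$.
\end{itemize}
We call a place \textbf{bad} if it lies over $S$, and \textbf{good} otherwise. The letter $C$ denotes a positive constant that depends only on these choices and may change from line to line.

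\subsection{The local pairing}

Let $v$ be a place of $K$, with $|a|_v=\exp(-\ord_va)$, and let $\bbC_v$ be the completion of an algebraic closure of $K_v$. Put $H_v(X):=\lim d^{-j}\log\|F^j(X)\|_v$. For $x,y\in\bbP^1(\bbC_v)$ with lifts $X,Y$, define
\begin{align*}
\ell_v(x,y)&:=-\log\frac{|X\wedge Y|_v}{\|X\|_v\|Y\|_v}\ge0,\\
G_v(x,y)&:=-\log|X\wedge Y|_v+H_v(X)+H_v(Y)-\frac{\log|\Res F|_v}{d(d-1)}.
\end{align*}
Thus $G_v$ is the Arakelov--Green function of $f$, and $G_v=\ell_v$ if $v$ is good. Suppose that $p$ is a place over $v$ of a finite extension $L$, with ramification index $e_p$. We set $\ell_p:=e_p\ell_v$ and $G_p:=e_pG_v$, using an embedding of $L$ in $\bbC_v$ that induces $p$. For distinct $x,y\in\bbP^1(L)$, the number $\ell_p(x,y)$ is an integer, and the product formula gives
\begin{equation}\label{eq:global}
\sum_pG_p(x,y)=[L:K]\bigl(\hh(x)+\hh(y)\bigr).
\end{equation}

For the rest of this section we fix $v$ and omit it from the notation. We use the following facts from \cite[Ch. 4 and \textsection10.2]{br}. Both $\ell$ and $G$ extend to the Berkovich line. There, $\ell(x,y)$ is the distance from the Gauss point $\zeta_0$ to the point where the paths from $x$ and $y$ to $\zeta_0$ meet. In particular, $\ell(x,z)\ge\min\{\ell(x,y),\ell(y,z)\}$. There is a bounded function $u$ with $G(x,y)=\ell(x,y)+u(x)+u(y)$, so $G\ge-C$. Finally,
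\begin{equation}\label{eq:pullback}
G(f(x),y)=\sum_{f(y')=y}G(x,y'),
\end{equation}
with preimages counted with multiplicity. It follows that
\begin{equation}\label{eq:lip}
\ell(f(x),f(x'))\ge\ell(x,x')-C
\qquad\text{and}\qquad
\ell(f^k(x),w)\ge\sum_{y\in f^{-k}(w)}m_y\,\ell(x,y)-C.
\end{equation}
At good places both inequalities hold with $C=0$.

We identify a point with its Dirac mass and write $\langle\alpha,\beta\rangle:=\iint G\,d\alpha\,d\beta$ for finitely supported measures. Let $\Xi_m:=f^{-m}(\zeta_0)$, a finite set of type II points, and let $\mu_m:=d^{-m}(f^m)^*\zeta_0$. This is a probability measure on $\Xi_m$. By \eqref{eq:pullback}, every point $x$ satisfies
\begin{equation}\label{eq:mum}
|\langle x,\mu_m\rangle|=d^{-m}|G(f^m(x),\zeta_0)|\le Cd^{-m}.
\end{equation}

\begin{lem}\label{lem:positive}
The pairing is positive semidefinite on finitely supported real measures that give no mass to $\bbP^1(\bbC_v)$. The associated seminorm satisfies $\|f_*\alpha\|\le\sqrt d\,\|\alpha\|$.
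\end{lem}

\begin{proof}
If $\alpha$ has total mass $M$, then $\langle\alpha,\alpha\rangle=\lim\langle\alpha-M\mu_m,\alpha-M\mu_m\rangle$ by \eqref{eq:mum}. On measures of mass zero, $G$ and $\ell$ define the same form. For each $t\ge0$, the relation $\ell(x,y)>t$ is symmetric and transitive, so its indicator function is a positive semidefinite kernel. Integrating over $t$ shows that $\ell$ is one as well.

By \eqref{eq:pullback}, the operators $f^*$ and $f_*$ are adjoint. Since $f_*f^*=d$, the operator $f^*$ multiplies seminorms by $\sqrt d$, and the last claim follows from Cauchy--Schwarz.
\end{proof}

The constant in the next lemma is the local Lyapunov exponent, given by DeMarco's formula \cite{demarco}.

\begin{lem}\label{lem:lyap}
There are constants $\Lambda_v$, vanishing at good places and satisfying $\sum_v\Lambda_v=\hcrit$, such that every type II point $\zeta$ satisfies
\[
G(\zeta,\zeta)=G(f(\zeta),f(\zeta))+\Lambda_v-\sum_cG(\zeta,c).
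\]
In particular, $G(\zeta,\zeta)\le C(m+1)$ for $\zeta\in\Xi_m$.
\end{lem}

\begin{proof}
Factor the Jacobian determinant of $F$ over $K$ as $\Jac(X)=a\prod_cX\wedge\tilde c$, where $\tilde c$ lifts $c$. Put $\rho:=\log|\Res F|/(d(d-1))$ and
\[
\Lambda_v:=\log|a|+\sum_cH(\tilde c)-(2d-2)\rho.
\]
The product formula gives $\sum_v\Lambda_v=\hcrit$. At a good place $\Jac$ has nonzero reduction, so $\Lambda_v=0$ by Gauss's lemma.

Write $H(z):=H(z,1)$, so that $G(\zeta,\zeta)=-\log\diam\zeta+2H(\zeta)-\rho$. We have $\diam f(\zeta)=|f'|_\zeta\diam\zeta$. Indeed, after affine changes of coordinates both $\zeta$ and $f(\zeta)$ are the Gauss point. The reduction of $f$ is then nonconstant, and so has nonzero derivative because the residue characteristic is zero. Now $f'=\Jac/(dF_2^2)$ and $H\circ f=dH-\log|F_2|$. Therefore
\[
G(f(\zeta),f(\zeta))-G(\zeta,\zeta)=-\log|\Jac|_\zeta+(2d-2)H(\zeta)=\sum_cG(\zeta,c)-\Lambda_v.
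\]
The final claim follows by induction on $m$, since $G\ge-C$.
\end{proof}

\subsection{Energies of finite sets}

The \textbf{energy} of distinct points $x_1,\dots,x_N\in\bbP^1(\bbC_v)$ is $E:=\sum_{i\ne j}G(x_i,x_j)$. Baker \cite{baker06} proved that $E\ge-CN\log N$. The exponent in Theorem~\ref{thm:lehmer} depends on having the best constant in this inequality.

\begin{prop}\label{prop:energy}
We have $E\ge-N(\Lambda_v\log_dN+C)$.
\end{prop}

\begin{proof}
For a point $x$ and $m\ge0$, let $\nu_m^x$ be the harmonic measure of $\Xi_m$ seen from $x$ \cite[Ch. 7]{br}. It is a probability measure on $\Xi_m$ for which there is a constant $a$ such that
\[
G(z,x)\ge\langle z,\nu_m^x\rangle+a\quad\text{for all $z$, with equality for $z\in\Xi_m$.}
\]
(The difference of the two sides is the Green function of the complement of $\Xi_m$ with pole at $x$.) Integrating against $\mu_m$ and using \eqref{eq:mum} gives $|a|\le Cd^{-m}$. Hence
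\begin{equation}\label{eq:balayage}
|G(\zeta,x)-\langle\zeta,\nu_m^x\rangle|\le Cd^{-m}\ \ (\zeta\in\Xi_m),
\qquad
G(x,y)\ge\langle\nu_m^x,\nu_m^y\rangle-Cd^{-m}.
\end{equation}
By convexity of $\|\cdot\|^2$, we also have $\|\nu_m^x\|^2\le\int G(\zeta,\zeta)\,d\nu_m^x(\zeta)\le C(m+1)$.

Take $m:=\lceil\log_dN\rceil$ and $\nu:=\sum_i\nu_m^{x_i}$. By \eqref{eq:balayage} and Lemma~\ref{lem:lyap},
\[
E\ge\|\nu\|^2-\int G(\zeta,\zeta)\,d\nu-CN
\ge\|\nu\|^2-mN\Lambda_v+\sum_{j<m}\sum_c\langle f^j_*\nu,c\rangle-CN.
\]
The measure $f_*^j\nu$ has mass $N$ and is supported on $\Xi_{m-j}$. By \eqref{eq:balayage} and Lemma~\ref{lem:positive},
\[
|\langle f^j_*\nu,c\rangle|\le\|f^j_*\nu\|\,\|\nu^c_{m-j}\|+CNd^{j-m}
\le Cd^{j/2}\sqrt{m-j+1}\,\|\nu\|+CNd^{j-m}.
\]
The sum of these bounds over $j$ and $c$ is at most $C\sqrt N\|\nu\|+CN$. Since $\|\nu\|^2-C\sqrt N\|\nu\|\ge-C^2N/4$, the proposition follows.
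\end{proof}

We also need to know that sets of small energy are well distributed. The argument is the regularization method of Favre and Rivera-Letelier \cite{frl}. Write $t^+:=\max\{t,0\}$, and let
\[
G^T(x,y):=\min\{\ell(x,y),T\}+u(x)+u(y),
\]
so that $G=G^T+(\ell-T)^+$.

\begin{lem}\label{lem:truncate}
There is a constant $C_0$ such that, for $N\ge2$, $T\ge C_0\log N$, and $y\in\bbP^1(\bbC_v)$,
\begin{enumerate}
\item $\sum_{i\ne j}(\ell(x_i,x_j)-T)^+\le E+CNT$;
\item $\bigl|\sum_iG^T(x_i,y)\bigr|\le E/\sqrt N+CT\sqrt N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x^T$ be the point at distance $T$ from $\zeta_0$ on the path to $x$, and let $m:=\lceil\log_dN\rceil$. If $C_0$ is large, then Lemma~\ref{lem:lyap} gives $\ell(\zeta,\zeta)\le T$ for all $\zeta\in\Xi_m$, so that $\ell(x,\zeta)=\ell(x^T,\zeta)$. By \eqref{eq:mum},
\[
u(x)-u(x^T)=\langle x,\mu_m\rangle-\langle x^T,\mu_m\rangle=O(1/N).
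\]
Thus $G(x^T,y^T)=G^T(x,y)+O(1/N)$. For $\nu:=\sum_ix_i^T$ we obtain
\[
0\le\|\nu\|^2\le E-\sum_{i\ne j}(\ell(x_i,x_j)-T)^++CNT,
\]
which proves (A). Part (B) follows from $|\langle\nu,y^T\rangle|\le\|\nu\|^2/\sqrt N+\sqrt N\|y^T\|^2$ and $\|y^T\|^2\le T+C$.
\end{proof}

\section{Ramification along an orbit}\label{sec:ramification}

Throughout this section, $g_L$ denotes the genus of a finite extension $L$ of $K$.

\subsection{An inequality for braids}

The following lemma is a form of the Milnor--Wood inequality. Its use for sections of surface bundles goes back to Morita \cite{morita} (see also \cite{bkm}), and a related monodromy argument proves Szpiro's inequality in \cite{abkp}. The lemma resembles Yamanoi's theorem on moving targets \cite{yamanoi}. What matters for us is that its error term does not grow with the number of targets, except through their collisions.

\begin{lem}\label{lem:braid}
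Let $a_0,\dots,a_s\in L$ be distinct, with $s\ge1$. Put $M_p:=\max_j\ell_p(a_j,\infty)=\max_j\log^+|a_j|_p$, and let $Z$ be the number of places $p$ at which $\ell_p(a_i,a_j)>0$ for some $i\ne j$. Then
\[
\sum_p(M_p-1)^+\le2g_L+Z+2\deg a_0+\deg a_1.
\]
\end{lem}

\begin{proof}
We use the fractional Dehn twist coefficient $\omega$ on the braid group with $s+1$ strands \cite{malyutin}, \cite[\textsection2]{fh}. This real-valued class function satisfies
\[
|\omega(\alpha\beta)-\omega(\alpha)-\omega(\beta)|\le1,\qquad
\omega(\alpha^j)=j\omega(\alpha),\qquad
\omega(\Delta^2\alpha)=\omega(\alpha)+1,
\]
where $\Delta^2$ is the full twist. It vanishes on any braid that can be written without one of the standard generators or its inverse \cite{malyutin}.

Let $\Sigma$ consist of the poles of the $a_j$ and the zeros of the differences $a_i-a_j$, so that $|\Sigma|\le\#\{p:M_p>0\}+Z$. Away from $\Sigma$, the functions $a_j$ map the curve of $L$ to the configuration space of $s+1$ points in $\bbC$. This gives a homomorphism from the fundamental group of the punctured curve to the braid group.

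Set $\delta_p:=\max_{i,j}\log|a_i-a_j|_p$, which is zero for $p\notin\Sigma$. In a local coordinate $t$ at $p\in\Sigma$, write $a_j=a_0+t^{-\delta_p}a_j^*$. The functions $a_j^*$ are holomorphic at $p$, and their values at $p$ are not all equal. Some line in $\bbC$ separates these values into two nonempty groups. The braid traced by the $a_j^*$ along a small loop around $p$ therefore omits a generator, up to conjugacy. The braid traced by the $a_j$ differs from it by $-\delta_p$ full twists, and so has $\omega=-\delta_p$.

The product of the loops around $\Sigma$ and of $g_L$ commutators is trivial. Each commutator is a product of two elements whose values of $\omega$ cancel. Hence
\[
\sum_p\delta_p\le2g_L+|\Sigma|.
\]
If $M_p>\log^+|a_0|_p$, then $\delta_p\ge M_p$, and in every case $\delta_p\ge\log|a_0-a_1|_p$. Thus
\[
\delta_p\ge M_p-\log^+|a_0|_p-\log^+|a_0-a_1|_p^{-1}.
\]
Summing over $p$ gives $\sum_pM_p\le2g_L+|\Sigma|+2\deg a_0+\deg a_1$. As the $M_p$ are nonnegative integers, this implies the lemma.
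\end{proof}

\subsection{A lower bound for the genus}

Call $x$ an \textbf{$n$-small point} if the points $x_j:=f^j(x)$ with $0\le j<n$ are distinct and $\hh(x)\le d^{-n}$. Whenever $x_j$ meets a critical point of $f^k$ lying over $w=\infty$, the function $x_{j+k}$ has a multiple pole. Lemma~\ref{lem:braid} charges these multiple poles to the genus.

\begin{prop}\label{prop:lower}
If $x\in\bbP^1(L)$ is $n$-small, then $2g_L\ge[L:K](\eta n-Cn^{4/5})$.
\end{prop}

\begin{proof}
We may assume that $n$ is large. Put $D:=[L:K]$ and $b:=\lceil n^{1/4}\rceil$, and let
\[
I:=\{0,\dots,n-b\},\qquad J:=\{0,\dots,n-b-k\}.
\]
For $i\in I$ we have $\hh(x_i)\le d^{-b}$, so $x_i$ differs from $w$ and from the points of $f^{-k}(w)$. Below, $y$ runs over $f^{-k}(w)$. We apply Lemma~\ref{lem:braid} to the $x_i$ with $i\in I$, and we define $M_p$ and $Z$ accordingly.

Let $E_p:=\sum G_p(x_i,x_j)$, summed over all $i\ne j$ in $\{0,\dots,n-1\}$. Since $\sum_{j<n}\hh(x_j)\le1$, equation \eqref{eq:global} gives $\sum_pE_p\le2nD$. We have $E_p\ge0$ at good places, and $E_p\ge-Ce_pn\log n$ at bad places by Proposition~\ref{prop:energy}. Therefore
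\begin{equation}\label{eq:Esum}
\sum_{p\text{ good}}E_p\le CDn\log n,\qquad\sum_{p\text{ bad}}E_p\le2nD.
\end{equation}
Next, set
\[
A_p:=\sum_{j\in J}\sum_y(m_y-1)G_p(x_j,y).
\]
By \eqref{eq:global}, we have $\sum_pA_p\ge|J|\eta D$. We now compare $A_p$ with $M_p$. At each place, choose $i^*\in I$ with $\ell_p(x_{i^*},w)=M_p$. The ultrametric inequality then gives $\ell_p(x_i,w)\le\ell_p(x_i,x_{i^*})$ for all $i\in I$.

\textbf{Case 1:} $p$ is good. By \eqref{eq:lip}, a collision persists along the orbit: $\ell_p(x_{i+s},x_{i'+s})\ge\ell_p(x_i,x_{i'})$. For $i,i'\in I$ and $0\le s<b$, these indices are still less than $n$. So if two of the $x_i$ with $i\in I$ collide at $p$, then $E_p\ge b$. By \eqref{eq:Esum},
\begin{equation}\label{eq:Z}
Z\le D|S|+CD\,\frac{n\log n}{b}.
\end{equation}
The pairs $(i+s,i^*+s)$ with $i\ne i^*$ and $0\le s<b$ are distinct, so persistence also gives $\sum_{i\in I,\,i\ne i^*}\ell_p(x_i,x_{i^*})\le E_p/b$.

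Since the numbers $\ell_p(x_j,y)$ are nonnegative integers, \eqref{eq:lip} implies that
\begin{equation}\label{eq:goodtangent}
\sum_y(m_y-1)\ell_p(x_j,y)\le\bigl(\ell_p(x_{j+k},w)-1\bigr)^+.
\end{equation}
Summing over $j\in J$ and treating the index $i^*$ separately, we find that
\[
A_p\le(M_p-1)^++E_p/b.
\]

\textbf{Case 2:} $p$ is bad. We work with $\ell=\ell_p/e_p$ and $E=E_p/e_p$. Put $T_0:=C_0\log n$ and $T:=T_0+C_1b$, where $C_1$ is a sufficiently large constant. Then $T\le Cb$. By Lemma~\ref{lem:truncate}(B) and the bound $G^T\ge-C$,
\[
\sum_{j\in J}G^T(x_j,y)\le E/\sqrt n+Cb\sqrt n.
\]
It remains to bound the terms $(\ell-T)^+$. If $\ell(x_j,y)>T$, then $(m_y-1)(\ell(x_j,y)-T)\le m_y\ell(x_j,y)-T$. Hence \eqref{eq:lip} gives
\begin{equation}\label{eq:badtangent}
\sum_y(m_y-1)(\ell(x_j,y)-T)^+\le\bigl(\ell(x_{j+k},w)-T+C\bigr)^+.
\end{equation}
If $j+k=i^*$, the right side is at most $M_p/e_p$. If $i=j+k\ne i^*$, then by \eqref{eq:lip} and the choice of $C_1$ it is at most $(\ell(x_{i+s},x_{i^*+s})-T_0)^+$ for every $0\le s<b$. Averaging over $s$ and using Lemma~\ref{lem:truncate}(A), we see that these indices contribute at most $(E+Cn\log n)/b$. Therefore
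\[
A_p\le(M_p-1)^++\theta E_p+Ce_p\Bigl(b\sqrt n+\frac{n\log n}{b}\Bigr),
\]
where $\theta:=1/b+\sum_y(m_y-1)/\sqrt n$ is independent of $p$ and is at most $C/b$.

We now sum over all places. By \eqref{eq:Esum} and the choice of $b$,
\[
(n-b-k)\eta D\le\sum_p(M_p-1)^++CDn^{4/5}.
\]
Since $\deg x_0$ and $\deg x_1$ are at most $CD$, Lemma~\ref{lem:braid} and \eqref{eq:Z} complete the proof.
\end{proof}

\subsection{An upper bound for the genus}

\begin{prop}\label{prop:upper}
Let $K'\subset K^S$ be finite over $K$, let $x\in\bbP^1(\Kbar)$, and put $L:=K'(x)$ and $N:=[L:K']$. Then
\[
2g_L\le[L:K]\bigl(\hcrit\log_dN+2N\hh(x)+C\bigr).
\]
\end{prop}

\begin{proof}
Put $D:=[L:K]$. By Riemann--Hurwitz, $2g_L\le CD+\sum_{p\text{ good}}(e_p-1)$. For a place $q$ of $K'$, let $E_q$ be the energy, with respect to $G_q$, of the $N$ conjugates of $x$ over $K'$. Applying \eqref{eq:global} in a Galois closure gives
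\[
\sum_qE_q=2[K':K]N(N-1)\hh(x)\le2DN\hh(x).
\]
By Proposition~\ref{prop:energy} and Lemma~\ref{lem:lyap}, the bad places contribute at least $-D(\hcrit\log_dN+C)$ to this sum.

A good place $q$ is unramified over $K$. A place $p$ of $L$ above $q$ corresponds to $e_p$ conjugates of $x$. These are Puiseux series with denominator $e_p$ and with a common reduction, so any two of them satisfy $\ell_q\ge1/e_p$. They contribute at least $e_p-1$ to $E_q$. Thus $\sum_{p\text{ good}}(e_p-1)\le\sum_{q\text{ good}}E_q$, and the result follows.
\end{proof}

\subsection{Lehmer's problem}

Comparing the two bounds gives the following:

\begin{thm}\label{thm:orbit}
Let $S$ be any finite set of places of $K$. There is a constant $C$ such that every $n$-small point $x$ satisfies
\[
\log_dD_S(x)\ge n/r-Cn^{4/5}.
\]
\end{thm}

\begin{proof}
We make the reductions of \textsection\ref{sec:setup}, at the cost of decreasing $n$ by a bounded amount. Put $N:=D_S(x)$. We may assume that $N\le d^n$, so that $N\hh(x)\le1$. Choose $K'\subset K^S$ finite over $K$ with $[K'(x):K']=N$. Propositions~\ref{prop:lower} and~\ref{prop:upper}, applied to $L=K'(x)$, give
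\[
\eta n-Cn^{4/5}\le\hcrit\log_dN+C.
\]
Now divide by $\hcrit$ and use Lemma~\ref{lem:w}.
\end{proof}

We can now prove our main result.

\begin{mainthm}
For every $\epsilon>0$ there is a constant $c>0$ such that $\hh(x)\ge c\,[K(x):K]^{-r-\epsilon}$ for every wandering point $x$.
\end{mainthm}

\begin{proof}
We have $\hh(x)>0$ by \cite{baker09}, and we may assume that $\hh(x)\le1/d$. Let $n$ be the largest integer with $\hh(x)\le d^{-n}$. Then $x$ is $n$-small, so Theorem~\ref{thm:orbit} gives $n\le(r+\epsilon)\log_dD_S(x)+O_\epsilon(1)$. Since $\hh(x)>d^{-n-1}$ and $D_S(x)\le[K(x):K]$, the theorem follows.
\end{proof}

\begin{rem}
The proof gives the same bound with $D_S(x)$ in place of $[K(x):K]$. In particular, the canonical heights of the wandering points of $\bbP^1(K^S)$ are bounded away from zero.
\end{rem}

\section{Degrees of periodic points}\label{sec:periodic}

A point of period $n$ is $n$-small, so Theorem~\ref{thm:orbit} applies to it. When $r=1$, we can remove the error term.

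\begin{thm}\label{thm:periodic}
Suppose that $r=1$, and let $S$ be any finite set of places of $K$. There is a constant $c>0$ such that $D_S(x)\ge cd^n$ for every point $x$ of period $n$.
\end{thm}

Thus the number of Galois orbits of points of period $n$ is bounded. Before giving the proof, we show that the hypothesis $r=1$ cannot be dropped, and that the number of orbits need not be one.

\subsection{Two examples}\label{sec:examples}

First, let $g(z):=z^2+t$ and $f:=g^r$, so that $d=2^r$. The critical points of $f$ in $\bbA^1$ are the points of $g^{-i}(0)$ for $0\le i<r$, and they lie in exactly $r$ grand orbits of $f$. If $n$ is prime to $r$, then a point of period $n$ for $g$ also has period $n$ for $f$. Its degree is at most $2^n=d^{n/r}$. So Theorem~\ref{thm:periodic} fails for every $r\ge2$, and the coefficient $1/r$ in Theorem~\ref{thm:orbit} is best possible.

Second, let $f(z):=z(z+t)^2$. The critical point $-t$ maps to the fixed point $0$, so $r=1$. If $g(z):=z(z^2+t)$, then $f(z^2)=g(z)^2$. A nonzero finite fixed point $z^2$ of $f^n$ therefore satisfies either $g^n(z)=z$ or $g^n(z)=-z$. Setting $t=0$ shows that each case accounts for $(3^n-1)/2$ distinct points. Both cases are Galois stable, so for all large $n$ there are at least two Galois orbits of points of period $n$.

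\subsection{Proof of Theorem~\ref{thm:periodic}}

We make the reductions of \textsection\ref{sec:setup} and assume that $n$ is large. Put $L:=K(x)$ and $D:=[L:K]$. By Theorem~\ref{thm:orbit}, we have $d^{n-o(n)}\le D\le d^n+1$. We will show that
\begin{equation}\label{eq:sharp}
2g_L-2\ge D(\eta n-C).
\end{equation}
This suffices. Indeed, by Riemann--Hurwitz the ratio $(2g_L-2)/[L:K]$ does not decrease when $L$ is enlarged. Proposition~\ref{prop:upper} and the inequality $\eta\ge\hcrit$ then give $\log_dD_S(x)\ge n-C$.

We apply Lemma~\ref{lem:braid} to the entire cycle $x_0,\dots,x_{n-1}$, with indices taken modulo $n$. Put $T:=C_2n$ at bad places, where $C_2$ is a sufficiently large constant, and $T:=0$ at good places.

Each $x_j$ generates $L$. The energies of its $D$ conjugates $x_j^\sigma$ add up to zero over the places of $K$, by \eqref{eq:global}. By Proposition~\ref{prop:energy}, each of these energies is therefore at most $CDn$. Hence Lemma~\ref{lem:truncate}(B) gives, for every bad $v$ and every $y\in\bbP^1(\bbC_v)$,
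\begin{equation}\label{eq:equi}
\Bigl|\sum_\sigma G_v^T(x_j^\sigma,y)\Bigr|\le Cn\sqrt D.
\end{equation}

\textbf{Step 1:} \emph{At each place, at most one index $j$ has $\ell(x_j,y)>T$ for some $y\in f^{-k}(w)$ with $m_y\ge2$.} Here $\ell=\ell_p/e_p$, and at good places all constants in this step are zero. For such a point $y$, we have
\begin{equation}\label{eq:contract}
\ell(f^k(z),f^k(z'))\ge\ell(z,z')+\min\{\ell(z,y),\ell(z',y)\}-C,
\end{equation}
because the polynomial $(F^k(X)\wedge F^k(X'))/(X\wedge X')$ vanishes when $X$ and $X'$ both lift $y$.

Suppose that two indices $j\ne j'$ have the stated property, and that $\ell(x_j,y)>T$. By \eqref{eq:lip}, the finite number $\lambda:=\ell(x_{j+k},x_{j'+k})$ exceeds $T-C$. Applying $f^{n-k}$ gives $\ell(x_j,x_{j'})\ge\lambda-Cn$, and hence $\ell(x_{j'},y)>T-Cn$. Now \eqref{eq:contract} yields $\lambda>\lambda+T-Cn$, a contradiction.

It follows that, at each place, the left side of \eqref{eq:goodtangent} or \eqref{eq:badtangent} is nonzero for at most one $j$. We sum $(m_y-1)G_p(x_j,y)$ over all $j$, $y$, and $p$, and we use \eqref{eq:equi} for the truncated terms. This gives
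\begin{equation}\label{eq:step1}
n\eta D\le\sum_p(M_p-1)^++D|S|+Cn^2\sqrt D\le\sum_p(M_p-1)^++CD.
\end{equation}

\textbf{Step 2:} \emph{We have $Z\le CD$.} There are at most $D|S|$ bad places. At a good place where two points of the cycle collide, the period $m$ of the reduction of $x$ is a proper divisor of $n$. The number of good places with $m=n/2$ is at most $\sum_{p\text{ good}}\ell_p(x,x_{n/2})$. This is at most $CD$, by \eqref{eq:global} and the bound $G\ge-C$.

Otherwise $m\le n/3$, and $x$ has the same reduction as a point of the set $Y$ of all points of period at most $n/3$. The set $Y$ is Galois stable, so $\sum_{y\in Y}\ell_p(x,y)$ is an integer. By \eqref{eq:global} and \eqref{eq:equi}, the number of such places is therefore at most
\[
\sum_{v\text{ good}}\sum_\sigma\sum_{y\in Y}\ell_v(x^\sigma,y)
=-\sum_{v\text{ bad}}\sum_\sigma\sum_{y\in Y}G_v(x^\sigma,y)
\le Cd^{n/3}n\sqrt D\le CD.
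\]

Combining Step 2 with \eqref{eq:step1} and Lemma~\ref{lem:braid} proves \eqref{eq:sharp}. \qed

\section{Galois groups of periodic points}\label{sec:galois}

We now return to the original field $K$. Let $S$ be a finite set of places outside which $f$ has good reduction, and put
\[
\Gamma_n:=\Gal(K^SK_n/K^S),
\]
which we view as a subgroup of $\Gal(K_n/K)$. If $M/K$ is a finite Galois extension, then $\Gal(K^SM/K^S)$ is generated by the inertia groups at the places not lying over $S$. The next lemma describes these groups. It generalizes the lemma of \cite{doyle} that separates the branch loci of different periods for $z^2+t$.

\begin{lem}\label{lem:inertia}
An inertia group at a place outside $S$ fixes every periodic point, apart from the points of at most $2r$ cycles. If $r=1$, these cycles can be taken to have the same period.
\end{lem}

\begin{proof}
Let $\bar f\in\bbC(z)$ be the reduction of $f$. If inertia moves a point $x$ of period $n$, then its reduction $\bar x$ is a multiple fixed point of $\bar f^n$. So $\bar x$ is parabolic, say with period $m$ and with multiplier a primitive $q$th root of unity. There is an integer $\nu\ge1$ such that $\bar x$ has multiplicity $\nu q+1$ as a fixed point of $\bar f^{mj}$ when $q\mid j$, and multiplicity one otherwise \cite[\textsection10]{milnor}.

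If $q=1$, the periodic points reducing to $\bar x$ have period $m$ and lie in at most $\nu+1\le2\nu$ cycles. If $q>1$, exactly one of them has period $m$, and it is fixed by inertia. The others have period $mq$ and lie in at most $\nu$ cycles.

It remains to show that the sum of $\nu$ over all parabolic cycles of $\bar f$ is at most $r$. The cycle of $\bar x$ has $\nu$ cycles of attracting petals. By Fatou's theorem \cite[\textsection10]{milnor}, each of them attracts a critical point with infinite orbit. Critical points attracted to different cycles of petals lie in different grand orbits. They are therefore reductions of wandering critical points of $f$ that lie in different grand orbits, and there are only $r$ such grand orbits.
\end{proof}

The following is the precise form of Theorem~\ref{thm:galois}. Let $R(n)$ be the number of $n$-cycles of $f$. Since $f$ has only finitely many parabolic cycles, $R(n)=(1+o(1))d^n/n$.

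\begin{thm}\label{thm:galois_precise}
\mbox{}
\begin{enumerate}
\item For all large $n$, the commutator subgroup of $\Gamma_n$ maps onto a product of alternating groups $\prod_iA_{m_i}$ with
\[
\min_im_i\ge d^{n/r-o(n)}\qquad\text{and}\qquad\sum_im_i\ge R(n)/r.
\]
\item Suppose that $r=1$. Then the fields $K^SK_n$ are linearly disjoint over $K^S$, and $\Gamma_n$ has a bounded number of orbits on the points of period $n$. The group $\Gamma_n$ acts on the set of $n$-cycles as the product of the full symmetric groups on its orbits.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\Gamma$ be the group of permutations of the $n$-cycles induced by $\Gamma_n$. By Lemma~\ref{lem:inertia}, it is generated by elements that move at most $2r$ cycles. By Theorem~\ref{thm:orbit}, each of its orbits $\Omega$ has at least $d^{n/r-o(n)}$ elements.

For each $\Omega$, choose a system $\overline\Omega$ of at least two blocks on which $\Gamma$ acts primitively. Let $s_\Omega$ be the size of a block, and let $N_\Omega$ be the kernel of this action. Some generator lies outside $N_\Omega$. It moves at least two whole blocks, so $s_\Omega\le r$ and $|\overline\Omega|\ge|\Omega|/r$. By a theorem of Jordan \cite[\textsection3.3]{dm}, a primitive group that contains a nontrivial element moving at most $2r$ points must contain the alternating group, once its degree is large in terms of $r$. Hence $\Gamma/N_\Omega$ is the alternating or symmetric group on $\overline\Omega$ when $n$ is large.

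Now group the orbits into classes according to their kernels. In the $i$th class, all the sets $\overline\Omega$ have the same size $m_i$. A generator outside the common kernel $N_i$ moves at least two blocks in every orbit of the class, so the numbers $s_\Omega$ in the class add up to at most $r$. The class thus contains at most $rm_i$ cycles, and it follows that $\sum_im_i\ge R(n)/r$.

The commutator subgroup $\Gamma'$ maps onto each $A_{m_i}$. The kernels $\Gamma'\cap N_i$ are distinct, because $N_i$ is the centralizer in $\Gamma$ of $\Gamma'/(\Gamma'\cap N_i)$. Since the groups $A_{m_i}$ are simple and nonabelian, $\Gamma'$ maps onto their product. This proves (A).

Now let $r=1$. The Galois group over $K^S$ of a finite compositum of the fields $K^SK_n$ is generated by inertia groups. By Lemma~\ref{lem:inertia}, each of these acts nontrivially on at most one $K_n$. The Galois group is therefore the direct product of the corresponding groups $\Gamma_n$. The bound on the number of orbits follows from Theorem~\ref{thm:periodic}. Finally, $\Gamma$ is generated by transpositions, and any such group is the product of the symmetric groups on its orbits.
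\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:galois}]
By part (A) and Stirling's formula,
\[
\log[K_n:K]\ge\sum_i\log\frac{m_i!}{2}\ge(1-o(1))\,\frac{R(n)}{r}\cdot\frac{n\log d}{r}=(1-o(1))\,\frac{d^n\log d}{r^2}.
\]
The second assertion is contained in part (B).
\end{proof}

For $z^2+t$ over $\bbC(t)$ we may take $S=\{\infty\}$. Then $K^S=K$, and part (B) recovers the linear disjointness proved in \cite{morton,doyle}. In general, the proof of part (A) attaches a large alternating group to every orbit of cycles, which gives the following:

\begin{cor}
Only finitely many periodic points of $f$ are solvable by radicals over $K$.
\end{cor}

The first example of \textsection\ref{sec:examples} shows that no argument treating all $n$-small points alike can improve the exponent $r$ in Theorem~\ref{thm:lehmer}. In that example, the $r$ critical orbits share their branch points. To go further, one would have to show that this cannot happen along a wandering orbit. We close with this problem.

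\begin{ques}
Does Proposition~\ref{prop:lower} hold for wandering points with $\hcrit$ in place of $\eta$ and an error term $o(n)$?
\end{ques}

A positive answer would give Conjecture~\ref{conj:lehmer}, up to $\epsilon$ in the exponent, for every map that is neither isotrivial nor Latt\`es.

\end{document}
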